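# The second term in the mean-field limit of many-body optimal transport and of minimal Riesz energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bindini and Bouchitté identified the $N\to\infty$ limit of the relaxed $N$-marginal transport cost and of its dual, the $N$-particle ground state energy in an external field. We determine the next term. For costs with a Riesz singularity $r^{-s}$ we treat the whole range $0<s<d$, allow loss of mass at infinity, and allow the particles to be confined to a rectifiable set of any dimension $m>s$. In particular, the jellium and uniform electron gas constants agree for all $0<s<d$, and the minimal Riesz energy on $\mathbb S^m$ has a two-term expansion for all $0<s<m$. For costs finite at the origin we compute the $1/N$ correction without assuming positive definiteness.

## 1. Introduction

### 1.1 Setting

Let $\ell:[0,\infty)\to[0,\infty]$ be lower semicontinuous, with $\ell(0)>0$ and $\ell(r)\to0$ as $r\to\infty$. We write $\ell(x)$ for $\ell(|x|)$. Let $\mathcal P_-$ be the set of sub-probability measures on $\mathbb R^d$, and let $\|\rho\|$ denote total mass.

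A *configuration* is a locally finite sum $X=\sum_i\delta_{x_i}$, with repetitions allowed. For an even kernel $k\ge0$ put
$$I_k(X)=\sum_{i\ne j}k(x_i-x_j),\qquad D_k(\sigma)=\langle k*\sigma,\sigma\rangle,$$
$$F_k(X,\sigma)=I_k(X)-2\langle k*\sigma,X\rangle+D_k(\sigma).$$
Thus $F_k$ is the jellium energy of $X$ in the background $\sigma$. We omit the index when $k=\ell$, and write $u_\rho=\ell*\rho$.

The relaxed transport cost of [BB, (2.1)] can be written as a minimum over random configurations:
$$\overline C_N(\rho)=\frac{\min\{\mathbb E I(X):\ \|X\|\le N,\ \mathbb EX=N\rho\}}{N(N-1)},\qquad \rho\in\mathcal P_-.$$
Its Fenchel conjugate on $C_0(\mathbb R^d)$ is
$$M_N(v)=\sup_{\|X\|=N}H_N(X),\qquad H_N(X)=\frac{\langle v,X\rangle}{N}-\frac{I(X)}{N(N-1)}.$$
Allowing $\|X\|\le N$ does not change this supremum.

The main theorem of Bindini and Bouchitté [BB, Theorems 3.9 and 4.2, Corollary 4.3] states that $\overline C_N$ increases and $\Gamma$-converges to
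$$C_\infty(\rho)=\min\Big\{\int D(\mu)\,\Pi(d\mu):\ \Pi\in\mathcal P(\mathcal P_-),\ \int\mu\,\Pi(d\mu)=\rho\Big\},\tag{1}$$
and that $M_N$ decreases to
$$M_\infty(v)=\max_{\rho\in\mathcal P_-}\{\langle v,\rho\rangle-D(\rho)\}=\max_{\rho\in\mathcal P_-}\{\langle v,\rho\rangle-C_\infty(\rho)\}.\tag{2}$$
For bounded $\ell$ it also gives $M_N-M_\infty\le(\sup\ell+\sup v_+)/N$. It gives no rate for singular $\ell$. The limit of $N(M_N-M_\infty)$ for bounded $\ell$ is left open in [BB, Remark 4.4].

### 1.2 Best previous results

For $\ell(r)=r^{-s}$ the following is known.

* **Prescribed marginal.** Cotar and Petrache [CP1] found the second term of $\overline C_N(\rho)$ for all $0<s<d$ and probability densities in $L^{1+s/d}(\mathbb R^d)$. Lewin, Lieb and Seiringer [LLS1] treated $d=3$, $s=1$. The coefficient is the uniform electron gas (UEG) constant.
* **External field.** Petrache and Serfaty [PS1] found the second term of the ground state energy for $s\ge d-2$, with confining potentials and regular equilibrium measures. The coefficient is the jellium constant. In this range it equals the UEG constant [CP2, LLS2]; see [Cs] for the quantum Coulomb analogue. As noted in [CP1], the method of [PS1] does not cover $s<d-2$.
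* **Flat tori.** For the periodized kernel, the second coefficient exists for all $0<s<d$ [HSSS].
* **Curved sets.** On $\mathbb S^m$ with $m\ge2$ and $0<s<m$, the second term of the minimal energy lies between two negative multiples of $N^{1+s/m}$ (see [BoHS, Chapter 6]). Beltrán, Giannitsi, Hardin and Matzke [BGHM] recently extended these bounds to homogeneous submanifolds. The existence of the coefficient, and its value in special dimensions, were conjectured by Kuijlaars and Saff [KS] for $m=2$ and by Brauchart, Hardin and Saff [BHS] in general. For the logarithmic energy on $\mathbb S^2$, the analogous limit exists [BS].

### 1.3 New results

Fix an integer $1\le m\le d$ and $0<s<m$. We use two hypotheses.

**(S)** $\Sigma\subset\mathbb R^d$ is closed and countably $\mathcal H^m$-rectifiable. For $x\in\Sigma$, the measure $\mathcal H^m(\Sigma\cap B(x,r))$ is at most $Cr^m$ for all $r>0$, and at least $r^m/C$ for $r\le1$.

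**(L)** $\ell(r)=\int_{(0,\infty)}e^{-tr^2}\alpha(dt)$ for a measure $\alpha\ge0$. It is finite for $r>0$, and $r^s\ell(r)\to1$ as $r\to0$.

Hypothesis (S) covers $\mathbb R^d$ and compact Lipschitz submanifolds. Hypothesis (L) covers the Riesz costs $r^{-s}$ and the screened costs $e^{-ar}r^{-s}$. Under (L), $D$ is convex, so $C_\infty=D$.

Call $\rho\in\mathcal P_-$ *admissible* if $\rho=f\,\mathcal H^m|_\Sigma$ with $f\in L^p$ for some $p>m/(m-s)$. No continuity of $f$ and no regularity of its support are assumed.

For a random finite configuration, define the indirect energy
$$\mathcal U_k(X)=\mathbb EI_k(X)-D_k(\mathbb EX)=\mathbb EF_k(X,\mathbb EX).$$
With $g(x)=|x|^{-s}$ and $\mathcal L^m$ Lebesgue measure, set
$$c_{m,s}=-\inf\Big\{\frac{\mathcal U_g(X)}{|Q|}:\ Q\subset\mathbb R^m\text{ a cube},\ \mathbb EX\le\mathcal L^m|_Q\Big\},\qquad 
\Theta(\rho)=c_{m,s}\int_\Sigma f^{1+s/m}d\mathcal H^m.\tag{3}$$
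We show in Section 2 that $0<c_{m,s}<\infty$.

**Theorem 1.** Assume (S) and (L), and let $\rho$ be admissible.

(a) Both
$$\inf\{F(X,N\rho):\ \operatorname{supp}X\subset\Sigma,\ \|X\|\le N\}\qquad\text{and}\qquad N(N-1)\overline C_N(\rho)-N^2D(\rho)$$
equal $-\Theta(\rho)N^{1+s/m}+o(N^{1+s/m})$.

(b) Let $m=d$, $\Sigma=\mathbb R^d$ and $v\in C_0(\mathbb R^d)$. If $\rho$ is a maximizer in (2), of any mass, then
$$M_N(v)=M_\infty(v)+\Theta(\rho)N^{s/m-1}+o(N^{s/m-1}).\tag{4}$$

(c) Let $v$ be continuous and bounded above on $\Sigma$. Define $M_N(v)$ using exactly $N$ points of $\Sigma$, and let $M_\infty(v)$ be the supremum of $\langle v,\cdot\rangle-D$ over probabilities on $\Sigma$. If $\rho$ attains this supremum, then (4) holds.

Comparing (a) with [CP1] shows that $c_{d,s}$ is the UEG constant. So (b) and (c) extend both the ground state expansion and the equality of the two constants to $0<s<d-2$. Part (c) also extends them to curved sets.

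**Corollary 2.** Let $\Sigma=\mathbb S^m$, or any compact $m$-dimensional submanifold on which a group of Euclidean isometries acts transitively. Let $\rho$ be its normalized volume. For $0<s<m$,
$$\min_{x_1,\dots,x_N\in\Sigma}\ \sum_{i\ne j}|x_i-x_j|^{-s}=D_g(\rho)N^2-\frac{c_{m,s}}{\mathcal H^m(\Sigma)^{s/m}}N^{1+s/m}+o(N^{1+s/m}).$$
Suppose that a lattice $\Lambda\subset\mathbb R^m$ of covolume one minimizes every Gaussian energy per point among periodic sets of density one. Then $c_{m,s}=-\zeta_\Lambda(s)$, where $\zeta_\Lambda$ is the analytic continuation of $\sum_{x\in\Lambda\setminus0}|x|^{-s}$.

The lattice hypothesis holds for $E_8$ and the Leech lattice [CKMRV]. This gives the conjectured coefficients on $\mathbb S^8$ and $\mathbb S^{24}$. For the triangular lattice, the hypothesis follows from the main theorem of the preprint [O]. Granting that theorem, the Kuijlaars–Saff conjecture for $0<s<2$ follows, including the term $-1.106\ldots N^{3/2}$ in Thomson's problem (counting ordered pairs). Nothing else here depends on [O].

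The integrability threshold in Theorem 1(b) is sharp.

**Proposition 3.** Let $\ell=g$, $0<s<d$, and $\delta_N\to0$. There is $v\in C_0(\mathbb R^d)$ whose maximizer in (2) has a density in $L^{d/(d-s)}$, and for which $M_N(v)-M_\infty(v)\ge\delta_N$ for infinitely many $N$.

The last result concerns [BB, Remark 4.4]. Let $\mathcal S(v)$ be the set of maximizers of $\langle v,\cdot\rangle-C_\infty$.

**Theorem 4.** Let $\ell$ be any cost as in Section 1.1 with $\ell(0)<\infty$. Put $\Delta(\rho)=\ell(0)\|\rho\|-C_\infty(\rho)$.

(a) For every $\rho\in\mathcal P_-$,
$$0\le C_\infty(\rho)-\overline C_N(\rho)\le\frac{\Delta(\rho)}{N-1},\qquad N\big(C_\infty(\rho)-\overline C_N(\rho)\big)\to\Delta(\rho).$$

(b) For $v\in C_0(\mathbb R^d)$,
$$N\big(M_N(v)-M_\infty(v)\big)\to\sup_{\rho\in\mathcal S(v)}\Delta(\rho),$$
provided one of the following holds:

1. the set $\{v>0\}$ is bounded;
2. every element of $\mathcal S(v)$ has mass one;
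3. $\ell(r)=\int_{(0,\infty)} e^{-tr^2}\alpha(dt)$ for a finite measure $\alpha\ge0$.

These three conditions control the particles that escape to infinity. We do not claim (b) without them.

### 1.4 Method

The main step is Proposition 5. Thinning a stationary point process by a *smooth* profile produces a competitor in (3) with almost the same energy per volume. This replaces the screening construction of [PS1], which requires $s\ge d-2$. The second ingredient is a nonnegative local energy density, which lets us localize by Fatou's lemma.

Several tools are borrowed. Blow-up to stationary processes follows Sandier and Serfaty (see [PS1, LS]). Writing the energy as an integral of squares follows [FdL]. Independent blocks and variable particle numbers are used as in [LLS1, CP1]. Gaussian comparison with lattices follows [PS2]. Theorem 4 uses jittered sampling (see [BoHS]) and the empirical-measure identity behind finite de Finetti theorems (see [CFV]).

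## 2. Preliminaries

Write $c=c_{m,s}$ and $G_t(x)=e^{-t|x|^2}$. Then
$$g=\int_0^\infty G_t\,\alpha_*(dt),\qquad \alpha_*(dt)=\frac{t^{s/2-1}}{\Gamma(s/2)}\,dt.$$
Since $0<s<m$,
$$\int_0^\infty\min(1,t^{-m/2})\,\alpha_*(dt)<\infty,\qquad\int_0^1t^{-m/2}\,\alpha_*(dt)=\infty.\tag{5}$$

**The constant.** Positive definiteness gives
$$F_{G_t}(X,\sigma)=D_{G_t}(X-\sigma)-\|X\|\ge-\|X\|.\tag{6}$$
If $\mathbb EX\le\mathcal L^m|_Q$, then (6) and $I_{G_t}\ge0$ give $\mathcal U_{G_t}(X)\ge-|Q|\min(1,(\pi/t)^{m/2})$. Hence $c<\infty$ by (5). A single uniform point in the unit cube shows $c>0$. By dilation,
$$\mathbb EX\le a\mathcal L^m|_Q\quad\Longrightarrow\quad\mathcal U_g(X)\ge-c\,a^{1+s/m}|Q|.\tag{7}$$
Note also that $\mathcal U_k$ is additive over sums of independent configurations.

**Potentials.** Let $\rho$ be admissible. We may assume $p<\infty$. Put $s'=m(1-1/p)>s$. Hölder's inequality gives $\rho(B(x,r))\le Cr^{s'}$. Since $\ell(r)\le Cr^{-s}$ for $r\le1$, the functions $\min(\ell,n)*\rho$ converge uniformly to $u_\rho$. Thus $u_\rho\in C_0(\mathbb R^d)$. Also $f\in L^{1+s/m}$, because $1+s/m<m/(m-s)$.

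**Rescaled costs.** Put $\varepsilon=N^{-1/m}$ and write $\varepsilon^s\ell(\varepsilon r)=\int e^{-tr^2}\alpha_N(dt)$. These functions converge pointwise to $r^{-s}$. The continuity theorem for Laplace transforms [Fel, XIII.1] gives
$$\alpha_N((0,T])\to\alpha_*((0,T])\qquad\text{for every }T>0.\tag{8}$$
Evaluating at $r=t^{-1/2}$ gives, uniformly in $N$,
$$\alpha_N((0,t])\le Ct^{s/2}\qquad(t\ge1).\tag{9}$$

**Rectifiability.** We use two standard facts.

**(R1)** [Fed, 3.2.18] For each $\eta>0$, the set $\Sigma$ is, up to an $\mathcal H^m$-null set, a countable disjoint union of $(1+\eta)$-bi-Lipschitz images of compact subsets of $\mathbb R^m$.

**(R2)** [AFP, Theorem 2.83, with Lebesgue differentiation] For a.e. $x\in\Sigma$ there is an $m$-plane $V_x$ with the following property. As $\varepsilon\to0$, the images of $\varepsilon^{-m}\mathcal H^m|_\Sigma$ and $\varepsilon^{-m}\rho$ under $y\mapsto(y-x)/\varepsilon$ converge vaguely to $\mathcal H^m|_{V_x}$ and $f(x)\mathcal H^m|_{V_x}$.

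At such a point, $\sup_r r^{-m}\rho(B(x,r))<\infty$. The lower bound in (S) also implies that every limit of points of $(\Sigma-x)/\varepsilon$ lies in $V_x$.

## 3. Stationary point processes

Let $Y$ be a stationary random configuration in $\mathbb R^m$, with intensity $\lambda$ and locally finite second moments. Its pair correlation measure $\gamma$ is defined by
$$\mathbb E\sum_{i\ne j}\varphi(y_i,y_j)=\iint\varphi(u,u+w)\,du\,\gamma(dw).$$
By Cauchy–Schwarz, $\gamma$ is uniformly bounded on unit cubes. The covariance $\gamma+\lambda\delta_0-\lambda^2\mathcal L^m$ is therefore a positive definite tempered distribution. By the Bochner–Schwartz theorem, there is a tempered measure $S\ge0$ such that
$$\int k\,d(\gamma-\lambda^2\mathcal L^m)=\int\widehat k\,dS-\lambda k(0)\tag{10}$$
for even Schwartz functions $k$. Here $\widehat k(\xi)=\int k(x)e^{-2\pi ix\cdot\xi}dx$. Define
$$W_t(Y)=\int G_t\,d\gamma-\lambda^2(\pi/t)^{m/2},\qquad W(Y)=\int W_t(Y)\,\alpha_*(dt).$$
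By (10), $W_t\ge-\min(\lambda,\lambda^2(\pi/t)^{m/2})$. So $W(Y)\in(-\infty,\infty]$ is well defined, by (5).

**Proposition 5.** $W(Y)\ge-c\,\lambda^{1+s/m}$.

*Proof.* Assume $W(Y)<\infty$. Split $g=g_0+g_1$, where $g_0=\int_0^1G_t\,\alpha_*(dt)$. Then $g_0$ is smooth and bounded, and $g_1\ge0$ is integrable. By (10) and Tonelli's theorem,
$$W(Y)=\int g_1\,d(\gamma-\lambda^2\mathcal L^m)+\int\widehat g_0\,dS-\lambda g_0(0),\tag{11}$$
with all terms finite. Here
$$\widehat g_0(\xi)=\int_0^1(\pi/t)^{m/2}e^{-\pi^2|\xi|^2/t}\alpha_*(dt).$$
This function is integrable, continuous away from $0$, and infinite at $0$. It is comparable to $|\xi|^{s-m}$ for $|\xi|\le1$ and decays rapidly at infinity. Hence $S(\{0\})=0$, and for $n$ large enough
$$b(\xi):=|\xi|^{s-m}(1+|\xi|)^{-n}\in L^1(S).$$

Take $\chi\in C_c^\infty((0,1)^m)$ with $0\le\chi\le1$. Keep each point $y$ of $Y$ independently with probability $\chi(y/L)$, and call the result $X_L$. Its intensity is at most $\lambda\mathcal L^m|_{[0,L]^m}$. Put
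$$\psi(w)=\int\chi(u)\chi(u+w)\,du,\qquad\psi_L=\psi(\cdot/L).$$
The definition of $\gamma$ and (7) give
$$\int g\psi_L\,d(\gamma-\lambda^2\mathcal L^m)=L^{-m}\mathcal U_g(X_L)\ge-c\,\lambda^{1+s/m}.\tag{12}$$

We claim that the left side tends to $\psi(0)W(Y)$ as $L\to\infty$. The contribution of $g_1$ converges by dominated convergence. Since $g_0\psi_L\in C_c^\infty$, the contribution of $g_0$ is, by (10),
$$\int\widehat g_0*\widehat{\psi_L}\,dS-\lambda g_0(0)\psi(0).$$
Now $\widehat{\psi_L}(\xi)=L^m|\widehat\chi(L\xi)|^2$ has integral $\psi(0)\le1$ and concentrates at the origin. Thus $\widehat g_0*\widehat{\psi_L}\to\psi(0)\widehat g_0$ pointwise away from $0$.

To dominate, split $\int\widehat g_0(\xi')\widehat{\psi_L}(\xi-\xi')\,d\xi'$ into two regions.

* The region $|\xi'|\ge|\xi|/2$ contributes at most $\sup_{|\xi'|\ge|\xi|/2}\widehat g_0(\xi')\le Cb(\xi)$.
* On the region $|\xi'|<|\xi|/2$, for $L\ge1$,
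$$\widehat{\psi_L}(\xi-\xi')\le CL^m(1+L|\xi|)^{-m-n}\le C|\xi|^{-m}(1+|\xi|)^{-n}.$$
The integral of $\widehat g_0$ over this region is at most $C|\xi|^s$.

So $0\le\widehat g_0*\widehat{\psi_L}\le Cb$ uniformly in $L\ge1$. Dominated convergence and (11) prove the claim.

Now (12) gives $\psi(0)W(Y)\ge-c\lambda^{1+s/m}$. Let $\psi(0)=\int\chi^2$ tend to $1$. ∎

## 4. The lower bound

### 4.1 A nonnegative energy density

On $\mathbb R^d$ put $\phi_t=G_{2t}$ and $n_t=(4t/\pi)^{d/2}$. Then
$$n_t\,\phi_t*\phi_t=G_t,\qquad \kappa:=2n_t\int\phi_t=2^{1+d/2}.$$
For a configuration $X$ and a background $\sigma\ge0$, define the following functions of $(t,z)$:
$$A=\phi_t*X(z),\qquad A_2=\phi_t^2*X(z),\qquad P=\phi_t*\sigma(z).$$
When $X$ and $\sigma$ are finite,
$$F_{G_t}(X,\sigma)=n_t\int_{\mathbb R^d}\big[(A-P)^2-A_2\big]dz.\tag{13}$$
Since $0\le\phi_t\le1$, we have $A_2\le\min(A,A^2)$. It follows that
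$$(A-P)^2-A_2+2P\ge(A-P-1)^2+A-1,\tag{14}$$
$$(A-P)^2-A_2\ge-2P\min(A,1).\tag{15}$$
Indeed, (14) is equivalent to $A_2\le A$. Inequality (15) follows from $A_2\le A^2$ when $A\le1$, and from (14) when $A\ge1$.

Fix $T\ge1$ and define
$$h(t,z)=n_t\big[(A-P)^2-A_2+2P\theta\big]\ge0,\qquad
\theta=\begin{cases}1,&t\le T,\\ \min(A,1),&t>T.\end{cases}$$
Set $h=\infty$ where $A=\infty$. For a measure $\beta$ on $(0,\infty)$ and $\Omega\subset\mathbb R^d$, let
$$\mathcal E(\Omega;X,\sigma,\beta)=\int_\Omega\int_0^\infty h(t,z)\,\beta(dt)\,dz.$$

**Lemma 6.** Let $\Omega$ be nonempty, bounded and open. Suppose $\beta_j\to\alpha_*$ and $\sigma_j\to\sigma$ vaguely, with $\sigma_j(B(0,r))\le C(1+r)^m$. If $\mathcal E(\Omega;X_j,\sigma_j,\beta_j)$ is bounded, then $(X_j)$ is vaguely precompact. If in addition $X_j\to X$ vaguely, then
$$\mathcal E(\Omega;X,\sigma,\alpha_*)\le\liminf_j\mathcal E(\Omega;X_j,\sigma_j,\beta_j).$$

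*Proof.* Fix $\tau\in(0,T)$. For $t\in(\tau/2,\tau)$ and $z\in\Omega$, (14) gives $h\ge n_t(A-1)$. For these $t$ and $z$ we also have $\phi_t(z-y)\ge C^{-1}e^{-4\tau|y|^2}$. Since $\liminf_j\beta_j((\tau/2,\tau))>0$, we get
$$\limsup_j\int e^{-4\tau|y|^2}X_j(dy)<\infty.$$
This proves precompactness.

As $\tau$ is arbitrarily small, the same bound controls the tails of all Gaussian sums. So if $X_j\to X$, the functions $A$, $A_2$ and $P$ converge locally uniformly on $(0,\infty)\times\mathbb R^d$ to the corresponding continuous functions for $(X,\sigma)$. Hence $h_j\to h$ locally uniformly, and $h$ is continuous off $\{t=T\}$.

Integrate against a continuous cutoff with values in $[0,1]$ and compact support in $((0,\infty)\setminus\{T\})\times\Omega$. Pass to the limit in $j$, then let the cutoff increase to $1$. ∎

Identify $\mathbb R^m$ with $\mathbb R^m\times\{0\}\subset\mathbb R^d$. Let $\omega_m$ be the volume of its unit ball.

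**Lemma 7.** For $a\ge0$, with the infimum taken over configurations in $\mathbb R^m$,
$$\liminf_{R\to\infty}\ \inf_Y\frac{\mathcal E(B(0,R);Y,a\mathcal L^m,\alpha_*)}{\omega_mR^m}\ \ge\ \kappa a\,\alpha_*((0,T])-c\,a^{1+s/m}.$$

*Proof.* We omit the last two arguments of $\mathcal E$. Suppose the left side is $q<\infty$, and choose configurations $Y_R$ realizing it along a sequence $R\to\infty$. Let $U_R$ be uniform in the ball of radius $R-\sqrt R$ in $\mathbb R^m$. Put $\Omega_j=(0,1)^m\times(-j,j)^{d-m}$.

For fixed $j$ and large $R$, we have $\Omega_j+U_R\subset B(0,R)$. Each point lies in this random set with probability at most $1/(\omega_m(R-\sqrt R)^m)$. Therefore
$$\limsup_R\ \mathbb E\,\mathcal E(\Omega_j;Y_R-U_R)\le q,$$
where $Y_R-U_R$ denotes the translated configuration.

By Lemma 6, $\mathcal E(\Omega_j;\cdot)$ has compact sublevel sets. So the laws of $Y_R-U_R$ are tight, and a subsequence converges in law to some $Y$. This limit is stationary, because for fixed $u\in\mathbb R^m$ the total variation distance between the laws of $U_R$ and $U_R+u$ tends to zero. Lower semicontinuity, followed by $j\to\infty$, gives
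$$\mathbb E\,\mathcal E(\Omega_\infty;Y)\le q,\qquad\Omega_\infty=(0,1)^m\times\mathbb R^{d-m}.$$

By (14), $\mathbb EA^2<\infty$ for some $(t,z)$. Hence $Y$ has locally finite second moments. Let $\lambda$ be its intensity. Stationarity and $n_t\phi_t*\phi_t=G_t$ give
$$n_t\,\mathbb E\int_{\Omega_\infty}(A^2-A_2)=\int G_t\,d\gamma,\qquad n_t\int_{\Omega_\infty}2P=\kappa a,$$
$$n_t\,\mathbb E\int_{\Omega_\infty}(P^2-2AP)=(a^2-2a\lambda)(\pi/t)^{m/2}.$$
Dropping the nonnegative term $2P\theta$ for $t>T$, we obtain
$$q\ge W(Y)+(\lambda-a)^2\int(\pi/t)^{m/2}\alpha_*(dt)+\kappa a\,\alpha_*((0,T]).$$
By (5), this forces $\lambda=a$. Proposition 5 finishes the proof. ∎

### 4.2 Localization

**Proposition 8.** Assume (S) and (L), and let $\rho$ be admissible. If $X_N$ are configurations in $\Sigma$ with $\|X_N\|\le N$, then
$$\liminf_N N^{-1-s/m}F(X_N,N\rho)\ge-\Theta(\rho).$$

*Proof.* Let $\widetilde X_N$ and $\sigma_N$ be the images of $X_N$ and $N\rho$ under $y\mapsto y/\varepsilon$. Write $\mathcal E_N(\Omega)=\mathcal E(\Omega;\widetilde X_N,\sigma_N,\alpha_N)$. Integrating (13) against $\alpha_N$ gives
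$$N^{-1-s/m}F(X_N,N\rho)=\frac{\mathcal E_N(\mathbb R^d)}N-\kappa\|\rho\|\alpha_N((0,T])-\int_{t>T}e_N(t)\,\alpha_N(dt),\tag{16}$$
where $e_N(t)=\frac{2n_t}{N}\int P\min(A,1)\,dz$.

*Step 1: small scales.* Put $w=2n_t\,\phi_t*\min(A,1)$. Then
$$e_N(t)=\int_\Sigma w(y/\varepsilon)f(y)\,d\mathcal H^m(y),\qquad 0\le w\le\min(\kappa,\,2G_t*\widetilde X_N).$$
The upper bound in (S) and $\|X_N\|\le N$ give
$$\int_\Sigma w(y/\varepsilon)\,d\mathcal H^m\le CN\varepsilon^mt^{-m/2}=Ct^{-m/2}.$$
By Hölder's inequality, $e_N(t)\le C\|f\|_p\,t^{-s'/2}$. Summing dyadically with (9), the last integral in (16) is at most $CT^{(s-s')/2}$, with $C$ independent of $N$ and $T$.

*Step 2: blow-up.* For $x\in\Sigma$ and integers $R\ge1$, put
$$q_R(x)=\liminf_N\frac{\mathcal E_N(B(x/\varepsilon,R))}{\omega_mR^m},\qquad q(x)=\liminf_Rq_R(x)\ge0.$$
Let $x$ satisfy (R2), and translate by $-x/\varepsilon$. If $q_R(x)<\infty$, apply Lemma 6 along a subsequence realizing $q_R(x)$. Its hypotheses hold by (8) and (R2). The limiting background is $f(x)\mathcal H^m|_{V_x}$, and the limiting configuration lies in $V_x$. By rotation invariance and Lemma 7,
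$$q(x)\ge\kappa f(x)\,\alpha_*((0,T])-c\,f(x)^{1+s/m}\qquad\text{for a.e. }x\in\Sigma.\tag{17}$$

*Step 3: integration.* Let $K$ be a finite union of the pieces in (R1). These pieces are compact and disjoint, so a ball of small radius $r$ meets at most one of them. The isodiametric inequality in $\mathbb R^m$ then gives
$$\mathcal H^m(K\cap B(z,r))\le(1+\eta)^{2m}\omega_mr^m\qquad\text{for all }z\in\mathbb R^d.$$
By Fubini's theorem, for fixed $R$ and large $N$,
$$\int_K\frac{\mathcal E_N(B(x/\varepsilon,R))}{\omega_mR^m}\,d\mathcal H^m(x)\le(1+\eta)^{2m}\frac{\mathcal E_N(\mathbb R^d)}N.$$
Apply Fatou's lemma in $N$ and then in $R$. Let $K$ exhaust $\Sigma$, and then let $\eta\to0$. With (17), this gives
$$\liminf_N\frac{\mathcal E_N(\mathbb R^d)}N\ge\int_\Sigma q\,d\mathcal H^m\ge\kappa\|\rho\|\alpha_*((0,T])-\Theta(\rho).$$
Insert this in (16). The two terms containing $\kappa$ cancel by (8). The remaining error is at most $CT^{(s-s')/2}$, which tends to zero as $T\to\infty$. ∎

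## 5. The upper bound

**Proposition 9.** Assume (S) and (L), and let $\rho$ be admissible. Then
$$\limsup_N N^{-1-s/m}\big(N(N-1)\overline C_N(\rho)-N^2D(\rho)\big)\le-\Theta(\rho).$$

*Proof.* We may assume $\rho\ne0$. Fix $c'\in(0,c)$. Choose a cube $Q$ and a random configuration $X_0$ with $\mathbb EX_0\le\mathcal L^m|_Q$ and $\mathcal U_g(X_0)<-c'|Q|$.

We may assume $\|X_0\|\le n_0$ for a constant $n_0$. To arrange this, replace $X_0$ by the empty configuration whenever $\|X_0\|>n_0$. This does not increase $\mathbb EI_g$, and it changes $D_g(\mathbb EX_0)$ arbitrarily little when $n_0$ is large.

*Step 1: independent blocks.* Fix a small $\eta>0$. There are finitely many compact sets $K_j\subset\mathbb R^m$, $(1+\eta)$-bi-Lipschitz maps $\Phi_j:K_j\to\Sigma$ with disjoint images, and numbers $a_j>0$ such that
$$\sum_ja_j\,\Phi_{j\#}(\mathcal L^m|_{K_j})\le(1-\eta)\rho,\qquad\sum_ja_j^{1+s/m}|K_j|\ge\int f^{1+s/m}-C\eta.\tag{18}$$
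To obtain them, take each chart $\Phi$ in (R1) and approximate $(1-\eta)(1+\eta)^{-m}f\circ\Phi$ from below by simple functions whose nonzero level sets are compact.

For each $j$, tile $\mathbb R^m$ by translates of $(Na_j)^{-1/m}Q$. Call a tile *good* if at most a fraction $\eta$ of it lies outside $K_j$. Since $K_j$ is compact, the total volume of the tiles meeting $K_j$ tends to $|K_j|$. Those among them that are not good therefore have total volume $o(1)$. So there are $(|K_j|+o(1))Na_j/|Q|$ good tiles.

In each good tile place an independent rescaled copy of $X_0$. Delete its points outside $K_j$, and map the others by $\Phi_j$. Call the result a *block*.

In the coordinates of $Q$, the deletion does not increase $\mathbb EI_g$. It lowers $D_g(\mathbb EX_0)$ by at most $2\eta|Q|\sup(g*1_Q)$. Moreover, for large $N$ and distinct $x,y\in K_j$ in one tile,
$$(1+\eta)^{-s-1}\le\frac{\ell(\Phi_j(x)-\Phi_j(y))}{g(x-y)}\le(1+\eta)^{s+1}.$$
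Hence each block has indirect energy at most $-(c'-C\eta)|Q|(Na_j)^{s/m}$, with $C$ independent of $\eta$ and $N$.

Let $X$ be the sum of all blocks. By (18) and additivity, $\mathbb EX\le(1-\eta)N\rho$ and
$$\limsup_NN^{-1-s/m}\mathcal U(X)\le-(c'-C\eta)\Big(\int f^{1+s/m}-C\eta\Big).\tag{19}$$

*Step 2: correcting the number of points and the marginal.* In this step constants may depend on $\eta$. There are $O(N)$ independent blocks, each with at most $n_0$ points. So $\|X\|\le CN$, and
$$\operatorname{Var}\langle\varphi,X\rangle\le CN\|\varphi\|_\infty^2\tag{20}$$
for bounded $\varphi$. By Chebyshev's inequality, $\mathbb P(\|X\|>N\|\rho\|)=O(1/N)$.

Let $X'$ be empty on this event and equal to $X$ otherwise. Then $\mathbb E\|X-X'\|=O(1)$ and $\mathbb E\|X-X'\|^2=O(N)$. Hence $X'$ also satisfies (20), and
$$\mathcal U(X')\le\mathcal U(X)+2N\|u_\rho\|_\infty\,\mathbb E\|X-X'\|=\mathcal U(X)+O(N).$$

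Independently choose $n\in\{\lfloor N\|\rho\|\rfloor,\lceil N\|\rho\|\rceil\}$ with mean $N\|\rho\|$. Put
$$J=n-\|X'\|\ge0,\qquad\nu=\frac{N\rho-\mathbb EX'}{\mathbb EJ}.$$
Then $\nu$ is a probability measure and $\nu\le\rho/(\eta\|\rho\|)$. So $u_\nu$ is bounded uniformly in $N$.

Add to $X'$ a further $J$ independent points of law $\nu$. The result $X''$ satisfies $\|X''\|=n\le N$ and $\mathbb EX''=N\rho$. Expanding the energy gives
$$\mathcal U(X'')=\mathcal U(X')+2\operatorname{Cov}\big(\langle u_\nu,X'\rangle,J\big)+(\operatorname{Var}J-\mathbb EJ)D(\nu).$$
By (20), the last two terms are $O(N)$. Therefore
$$N(N-1)\overline C_N(\rho)-N^2D(\rho)\le\mathcal U(X'')\le\mathcal U(X)+O(N).$$
Use (19), then let $\eta\to0$ and $c'\to c$. ∎

## 6. Proofs of the results for singular costs

### Proof of Theorem 1

Since $\mathcal U(X)=\mathbb EF(X,\mathbb EX)$, the first quantity in (a) is at most the second. Propositions 8 and 9 therefore prove (a).

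For (b) and (c), average $H_N$ over an optimal random configuration for $\overline C_N(\rho)$. In case (c) this configuration has exactly $N$ points, all in $\Sigma$. We get
$$M_N-M_\infty\ge D(\rho)-\overline C_N(\rho)=(\Theta(\rho)+o(1))N^{s/m-1}.$$

For the converse, put $b=\langle v-2u_\rho,\rho\rangle$ and $\zeta=2u_\rho-v+b$. Then $M_\infty=D(\rho)+b$. Differentiating along the segment from $\rho$ to a compactly supported competitor $\nu$ of finite energy gives $\langle2u_\rho-v,\nu\rangle\ge-b$.

Take for $\nu$ the normalized restriction of $\mathcal H^m$ to $\Sigma\cap B(x,r)$, and let $r\to0$. Continuity of $u_\rho$ and $v$ yields $\zeta\ge0$ everywhere on $\Sigma$. For $\|X\|=N$, substituting $v=2u_\rho+b-\zeta$ gives
$$N(N-1)\big(M_\infty-H_N(X)\big)=F(X,N\rho)+(N-1)\langle\zeta,X\rangle+2\langle u_\rho,X\rangle-ND(\rho).\tag{21}$$
The right side is at least $F(X,N\rho)-ND(\rho)$. Part (a) completes the proof. ∎

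### Proof of Corollary 2

By convexity and averaging over the isometry group, $\rho$ minimizes $D_g$ among probabilities on $\Sigma$. Theorem 1(c) with $v=0$ gives the expansion.

Now let $\Lambda$ be as in the statement, and put
$$w_\Lambda(t)=\sum_{x\in\Lambda\setminus0}G_t(x)-(\pi/t)^{m/2}.$$
The classical theta-function continuation of the Epstein zeta function reads $\zeta_\Lambda(s)=\int w_\Lambda\,d\alpha_*$ for $0<s<m$. A uniformly translated copy $Y$ of $\Lambda$ has $W_t(Y)=w_\Lambda(t)$. Proposition 5 gives $\zeta_\Lambda(s)\ge-c$.

Conversely, apply Theorem 1(a) in $\mathbb R^m$ to the uniform measure on the unit cube, and dilate. This gives random configurations $X_N$ of exactly $N$ distinct points, with $\mathbb EX_N=\mathcal L^m|_Q$, $|Q|=N$, and $\mathcal U_g(X_N)/N\to-c$.

Fill the cube $kQ$ with $k^m$ independent translated copies of $X_N$, and extend periodically. Distinct cells are independent unless they differ by a period, and such pairs contribute $o(1)$ as $k\to\infty$. The expected $G_t$-energy per point therefore tends to
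$$(\pi/t)^{m/2}+\mathcal U_{G_t}(X_N)/N.$$
Optimality of $\Lambda$ gives $\mathcal U_{G_t}(X_N)/N\ge w_\Lambda(t)$. Integrate against $\alpha_*$ and let $N\to\infty$ to obtain $-c\ge\zeta_\Lambda(s)$. ∎

### Proof of Proposition 3

Put $p_*=d/(d-s)$, and consider the density $\max(|x|,\delta)^{s-d}1_{|x|<1}$ as $\delta\to0$. Its potential is maximal at the origin, where it has order $\log(1/\delta)$. The potential stays bounded outside any fixed neighbourhood of the origin. The $L^1$ norm of the density is bounded, and its $L^{p_*}$ norm has order $(\log(1/\delta))^{1/p_*}$.

Normalize these densities and add translates. For any finite set $E$ and any $h>0$, we obtain a bounded, compactly supported density $\sigma\ge0$ such that $u_\sigma\ge2h$ on $E$, $u_\sigma\le3h$ everywhere, and $\|\sigma\|_1+\|\sigma\|_{p_*}$ is as small as we wish.

Also, if $\mu\in\mathcal P_-$ and $u_\mu\in C_0$, positive definiteness shows that $\mu$ is the maximizer for the potential $2u_\mu$. Thus $M_\infty(2u_\mu)=D(\mu)$.

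Choose $N_k\uparrow\infty$ with $\delta_{N_k}\le2^{-k}$, and set $\rho_0=0$. Given $\rho_{k-1}$, choose a configuration $X_k$ of $N_k$ points such that, for the potential $2u_{\rho_{k-1}}$,
$$H_{N_k}(X_k)\ge D(\rho_{k-1})-2^{-k}.$$
This is possible because $M_N\ge M_\infty$. Choose $\sigma_k$ as above, with $E=\operatorname{supp}X_k$, $h=2^{-k}$ and $\|\sigma_k\|_1+\|\sigma_k\|_{p_*}\le2^{-k}/12$. Put $\rho_k=\rho_{k-1}+\sigma_k$.

Then $\rho=\sum_k\sigma_k$ belongs to $\mathcal P_-\cap L^{p_*}$, and $v=2u_\rho\in C_0$, with $u_\rho\le3$. Moreover $D(\rho)-D(\rho_{k-1})\le6\|\rho-\rho_{k-1}\|\le2^{-k}$. Testing with $X_k$ gives
$$M_{N_k}(v)\ge D(\rho_{k-1})+3\cdot2^{-k}\ge M_\infty(v)+\delta_{N_k}.\qquad∎$$

## 7. Proof of Theorem 4

For a configuration $X$ with $\|X\|\le N$, put $\mu=X/N$. Then
$$I(X)=N^2D(\mu)-N\ell(0)\|\mu\|.\tag{22}$$

**Part (a).** Decomposing $\rho$ into Dirac masses in (1) shows $C_\infty(\rho)\le\ell(0)\|\rho\|<\infty$. Take expectations in (22) and use (1). This gives
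$$(N-1)\overline C_N(\rho)\ge NC_\infty(\rho)-\ell(0)\|\rho\|.\tag{23}$$
Together with $\overline C_N\le C_\infty$, this is the stated inequality.

For the limit, let $\mu\in\mathcal P_-$ with $D(\mu)<\infty$. Suppose $N\mu=\sum_{i=1}^N\sigma_i$ with $\sigma_i\in\mathcal P_-$. Choose points independently with laws $\sigma_i$, the $i$-th point being absent with probability $1-\|\sigma_i\|$. This shows
$$r_N(\mu):=(N-1)\overline C_N(\mu)-ND(\mu)\le-\frac1N\sum_iD(\sigma_i)\le0.$$

Fix $0<a<\ell(0)$ and $\eta>0$. By lower semicontinuity, $\ell>a$ on some interval $[0,\delta]$. Choose disjoint Borel sets $E_1,\dots,E_n$ of positive mass and diameter at most $\delta$, carrying all but $\eta$ of the mass of $\mu$.

For each $j$, let $\lfloor N\mu(E_j)\rfloor$ of the $\sigma_i$ equal the normalized restriction of $\mu$ to $E_j$. Divide the rest of $N\mu$ equally among the remaining indices. Then
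$$\sum_iD(\sigma_i)\ge a\big(N(\|\mu\|-\eta)-n\big).$$
Letting $N\to\infty$, then $\eta\to0$ and $a\to\ell(0)$, gives $\limsup_Nr_N(\mu)\le-\ell(0)\|\mu\|$.

Let $\Pi$ be optimal in (1). Since $\overline C_N$ is convex and lower semicontinuous, Jensen's inequality gives
$$(N-1)\overline C_N(\rho)-NC_\infty(\rho)\le\int r_N\,d\Pi.$$
As $r_N\le0$, Fatou's lemma bounds the upper limit of the right side by $-\ell(0)\|\rho\|$. With (23), this proves (a).

**Part (b).** For $\rho\in\mathcal S(v)$ we have $M_N-M_\infty\ge C_\infty(\rho)-\overline C_N(\rho)$. So (a) gives the lower bound, for every $v\in C_0$.

For the upper bound, choose $X_N$ with $\|X_N\|\le N$ and $H_N(X_N)\ge M_N-N^{-2}$. Put $\mu_N=X_N/N$. By (22),
$$H_N(X_N)=\langle v,\mu_N\rangle-D(\mu_N)+\frac{\ell(0)\|\mu_N\|-D(\mu_N)}{N-1}.$$
Hence $\langle v,\mu_N\rangle-D(\mu_N)\to M_\infty$, and
$$(N-1)(M_N-M_\infty)\le\ell(0)\|\mu_N\|-D(\mu_N)+1/N.\tag{24}$$
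Pass to a subsequence that realizes the upper limit of the left side and along which $\mu_N\to\rho$ weakly*. Since $D$ is lower semicontinuous, $\rho$ maximizes $\langle v,\cdot\rangle-D$. Thus $\rho\in\mathcal S(v)$ and $D(\rho)=C_\infty(\rho)$. By (24), it suffices to have $\limsup\|\mu_N\|\le\|\rho\|$.

Under condition 2 this is immediate. Under condition 1, we first delete from $X_N$ all points where $v\le0$, which does not decrease $H_N$. The measures $\mu_N$ then have a common compact support, so their masses converge to $\|\rho\|$.

Under condition 3, choose $\|X_N\|=N$ and argue as follows. In (13), bound the integrand below by $-A_2$ on $B(0,R)$, and by $-2P$ outside it, using (15). This gives
$$\frac{F_{G_t}(X_N,N\rho)}N\ge-\big\langle n_t\phi_t^2*1_{B(0,R)},\,\mu_N\big\rangle-2n_t\int_{|z|\ge R}\phi_t*\rho\,dz.$$
The test function in the first term belongs to $C_0$ and is at most $1$. Letting $N\to\infty$ and then $R\to\infty$ gives $\liminf_N F_{G_t}(X_N,N\rho)/N\ge-\|\rho\|$. The measure $\alpha$ has total mass $\ell(0)$, so (6) and Fatou's lemma give
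$$\liminf_NF(X_N,N\rho)/N\ge-\ell(0)\|\rho\|.$$

Identity (21) holds in this setting too, and testing maximality against Dirac masses gives $\zeta\ge0$. Since $u_\rho\in C_0$, we have $\langle u_\rho,\mu_N\rangle\to D(\rho)$. Dividing (21) by $N$ yields
$$\limsup_N(N-1)(M_N-M_\infty)\le\ell(0)\|\rho\|-D(\rho)=\Delta(\rho).\qquad∎$$
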